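\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\newcommand{\e}{\mathrm{e}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title{Tunneling for the $\overline{\partial}$-complex in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the $\db$-operator on $(0,q)$-forms with values in a high power
$L^k$ of a Hermitian line bundle, over a compact complex manifold of any
dimension. When the curvature changes signature along a fold, we prove a Weyl
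law for the singular values of size $\e^{-k\tau}$, $0<\tau<\tau_0$. The
tunneling action is that of a family of holomorphic strips crossing the fold.
These strips solve a double obstacle problem for the homogeneous complex
Monge--Amp\`ere equation.

For a generic metric, we show that the number of tunneling rates below $\tau$
behaves like $\kappa\tau^{2/3}k^n$ for small $\tau$, with an explicit
constant $\kappa$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\textbf{The setting.} A semiclassical operator with complex symbol $p$ has
quasimodes at the zeros of $p$ where $i^{-1}\{p,\overline p\}>0$. Its adjoint
has them where the bracket has the other sign \cite{DSZ}. The resulting small
singular values measure the tunneling between the two regions. When the zero
set has positive dimension there are many of them, and one asks how their
exponential rates are distributed.

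Sj\"ostrand and Vogel \cite{SV} answered this question for
$\e^{-\phi/h}\circ h\db\circ\e^{\phi/h}$ on a torus and on a cylinder, for two
weights depending on one real variable. By separating variables they found an
action $S_0$ on the characteristic set whose distribution under the symplectic
volume is the distribution of the rates. They suggested that, in general, this
role should be played by action integrals along complex curves joining the two
regions. Hitrik, Sj\"ostrand and Vogel \cite{HSV} then treated smooth weights
on a compact Riemann surface. There the leading term comes from a double
obstacle problem for the Laplacian.

In several variables, tunneling takes place between any two consecutive degrees
of the $\db$-complex. The total number of small eigenvalues is known from
Demailly's work on holomorphic Morse inequalities \cite{De85,Bi}, and Berman
\cite{Be} related averages of their logarithms to the analytic torsion. See
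also \cite{Fi} for Toeplitz operators and \cite{LNV} for the Witten complex.
We know of no published formula for the distribution of the rates in dimension
two or more. The proof in \cite{HSV} solves the $\db$-equation on open subsets
of a Riemann surface. In higher dimension the corresponding sets need not be
pseudoconvex, and in positive degree the weights are not plurisubharmonic.

This paper gives such a formula in every dimension and every degree, for rates
in a fixed interval $]0,\tau_0[$. No analyticity, K\"ahler or positivity
assumption is made.

\medskip
\textbf{The model.} Let $X$ be a compact connected complex manifold of
dimension $n$, with a Hermitian metric and volume element $dV$. Let $L\to X$ be
a holomorphic line bundle with a smooth metric, written $|u|\e^{-\phi}$ in
local holomorphic trivializations. We fix $0\le q\le n-1$ and study
\begin{equation}
 P_k=\db:\ \Omega^{0,q}(X,L^k)\longrightarrow\Omega^{0,q+1}(X,L^k),
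 \qquad k\to\infty .
\end{equation}
With $h=1/k$, the operator $hP_k$ is locally unitarily equivalent to
$\e^{-\phi/h}\circ h\db\circ\e^{\phi/h}$. For a real function $w$ on $X$ put
\[
 \theta=\frac i\pi\partial\db\phi,\qquad
 \theta_w=\theta+\frac i\pi\partial\db w .
\]
At a given point, in suitable orthonormal coordinates,
$\theta=\sum\lambda_j\frac i2dz_j\wedge d\overline z_j$ with
$\lambda_1(\theta)\le\dots\le\lambda_n(\theta)$. Let
$m_i(\theta)=|\lambda_1\cdots\lambda_n|$ if exactly $i$ eigenvalues are
negative, and $m_i(\theta)=0$ otherwise. This is a continuous function of
$\theta$. We put
\begin{equation}
 X(i)=\{m_i(\theta)>0\},\qquad
 M_q(\theta)=\sum_{i\le q}(-1)^{q-i}\int_Xm_i(\theta)\,dV .
\end{equation}
The sets $X(q)$ and $X(q+1)$ take the place of the two regions $\Sigma_\pm$ of
\cite{SV}. They are separated by
\[
 \Gamma=\{\lambda=0\},\qquad\text{where }\lambda:=\lambda_{q+1}(\theta),
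\]
which we assume to be nonempty. We call $\Gamma$ a \emph{fold} if
\begin{equation}\label{F}\tag{F}
 \text{at each point of $\Gamma$, $K:=\ker\theta$ is a complex line and
 $d\lambda|_K\ne0$.}
\end{equation}
For $n=1$ this is the condition of \cite{SV,HSV} that
$\{p,\{p,\overline p\}\}\neq0$ where $p=\{p,\overline p\}=0$. It is stable
under $C^3$-small changes of $\phi$. It holds, for example, with $q=0$ for a
metric $\phi=g(\log|z|)$ on the hyperplane bundle of $\mathbb P^n$ which is
positively curved near $0$ and near infinity, if $g'>0$ and $g''$ has simple
zeros.

\section{The main result}

Let $t_1\le t_2\le\dots$ be the positive singular values of $P_k$, with
multiplicity. For $\tau>0$ define
\begin{equation}
\begin{split}
 N_q(k,\tau)&=\#\{j;\ t_j\le\e^{-k\tau}\}+\chi_q(k),\\
 \chi_q(k)&=\sum_{i\le q}(-1)^{q-i}\dim H^i(X,L^k).
\end{split}
\end{equation}
For $q=0$ this counts all singular values in $[0,\e^{-k\tau}]$, zero included.
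For $q\ge1$, $N_q+N_{q-1}$ is the number of eigenvalues in $[0,\e^{-2k\tau}]$
of the Kodaira Laplacian on $(0,q)$-forms.

\subsection{Weyl asymptotics}
Let $\St=\{\zeta=x+iy;\ |y|\le1\}$. A \emph{tunneling strip} is a $C^1$ map
$f:\St\to X$, holomorphic in the interior, together with a $C^1$ field $\eta$
of $(1,0)$-covectors along $f$, such that
\begin{equation}\label{strip}
 \xi:=\eta+(\partial\phi)\circ f\ \text{ is holomorphic},
 \qquad \eta=0\ \text{ on }\partial\St .
\end{equation}
The first condition does not depend on the chart or on the trivialization.
Thus $(f,\xi)$ is a holomorphic curve with boundary on the graph of
$\partial\phi$. The form $2\Rea(\eta\cdot f'\,d\zeta)$ is closed and vanishes
on $\partial\St$. Its integral from the lower edge to the upper edge is the
\emph{action} of the strip. For $\phi=(\Ima z)^3/3$, the strip
$f(\zeta)=\epsilon\zeta$, $\xi=-i\epsilon^2/2$ has action $\frac43\epsilon^3$,
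which is the value $S_0(-\epsilon^2)$ in \cite{SV}.

We also consider the double obstacle problem
\begin{equation}\label{DO}
 -\tau\le w\le0,\qquad
 \begin{cases}
 \lambda_{q+1}(\theta_w)\ge0&\text{a.e. on }\{w>-\tau\},\\
 \lambda_{q+1}(\theta_w)\le0&\text{a.e. on }\{w<0\}.
 \end{cases}
\end{equation}
Between the obstacles it implies $\theta_w^n=0$. For $n=1$ and $L$ trivial it
is the problem of \cite{HSV}.

\begin{thm}\label{thm:action}
Assume \eqref{F}. There are $\tau_0>0$ and a continuous function $S$ from a
neighborhood of $\Gamma$ to $[0,\tau_0[$, vanishing exactly on $\Gamma$, such
that the following holds for $0<\tau<\tau_0$.

1. The set $\{S\le\tau\}$ is compact and is a union of tunneling strips of
action $\tau$. Their upper edges fill $\{S=\tau\}\cap X(q)$ and their lower
edges fill $\{S=\tau\}\cap X(q+1)$. These two sets are Lipschitz
hypersurfaces.

2. The problem \eqref{DO} has exactly one solution $w_\tau\in C^{1,1}(X)$, and
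\[
 \{-\tau<w_\tau<0\}=\{S<\tau\}.
\]
\end{thm}

The second statement shows that $S$ is intrinsic. Our main result is that $S$
is the tunneling action.

\begin{thm}\label{thm:weyl}
Assume \eqref{F}. For $0<a<b<\tau_0$ we have, as $k\to\infty$,
\begin{equation}\label{weyl}
 \#\{j;\ t_j\in[\e^{-kb},\e^{-ka}]\}
 =\frac{k^n}{n!}\int_{X(q)\cap S^{-1}([a,b])}|\theta^n|+o(k^n).
\end{equation}
Moreover, for $0<\tau<\tau_0$,
\begin{equation}\label{weyl2}
 \lim_{k\to\infty}\frac{N_q(k,\tau)}{k^n}
 =\frac{(-1)^q}{n!}\int_{\{w_\tau=0\}}\theta^n
 =\inf_{\substack{w\in C^\infty(X;\R)\\ -\tau\le w\le0}}M_q(\theta_w).
\end{equation}
\end{thm}

The second equality is a version at finite $\tau$ of Demailly's proposed
converse to the holomorphic Morse inequalities \cite{De11}, which formally
corresponds to $\tau=\infty$.

For $n\ge2$, condition \eqref{F} is open but need not be generic: $K$ may
become tangent to $\Gamma$, or have dimension greater than one. The behavior
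for small $\tau$ can still be found, under the condition
\begin{equation}\label{G}\tag{G}
 \begin{gathered}
 \text{at each point of $\Gamma$, the map $v\mapsto(\nabla_v\theta)|_{K}$
 from $TX$}\\
 \text{to the Hermitian forms on $K=\ker\theta$ is onto.}
 \end{gathered}
\end{equation}
This follows from \eqref{F}. By Thom's transversality theorem it holds for an
open dense set of smooth metrics on $L$. Let $\Gamma'\subset\Gamma$ be the set
where $\dim_\C K=1$. It is a smooth hypersurface, whose area element we denote
by $d\sigma$.

\begin{thm}\label{thm:generic}
Assume \eqref{G} and put
\begin{equation}
 \kappa=\frac12\Big(\frac3{4\pi}\Big)^{2/3}\int_{\Gamma'}
 \big\|d\lambda|_K\big\|^{4/3}\prod_{j\ne q+1}|\lambda_j|\,
 \frac{d\sigma}{|d\lambda|}.
\end{equation}
Then $\kappa<\infty$ and, as $\tau\to0$,
\[
 \limsup_{k\to\infty}\big|k^{-n}N_q(k,\tau)-M_q(\theta)+\kappa\tau^{2/3}\big|
 =o(\tau^{2/3}).
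\]
\end{thm}

For $n=1$ the constant agrees with the one in \cite{HSV}.

Both counting theorems come from one inequality, which holds for every metric
and every $\tau$. An \emph{admissible path} is a real Lipschitz function
$w(s,x)=w_s(x)$ on $[0,\tau]\times X$ with $w_0=0$ and $w_s$ bounded in
$C^{1,1}(X)$. Writing $\dot w=\partial_sw$, we define its \emph{defect} by
\begin{equation}
 \mathcal E(s)=\int_X\Big(|\dot w_s|\,m_q(\theta_{w_s})
 +|\dot w_s+1|\,m_{q+1}(\theta_{w_s})\Big)dV .
\end{equation}

\begin{thm}\label{thm:transport}
For every admissible path,
\begin{equation}\label{transport}
 \limsup_{k\to\infty}\int_0^\tau
 \big|k^{-n}N_q(k,s)-M_q(\theta_{w_s})\big|\,ds
 \le\int_0^\tau\mathcal E(s)\,ds .
\end{equation}
If each $w_s$ solves \eqref{DO} with $\tau$ replaced by $s$, then for almost
every $s$ we have $\mathcal E(s)=0$ and
$M_q(\theta_{w_s})=\frac{(-1)^q}{n!}\int_{\{w_s=0\}}\theta^n$.
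\end{thm}

The idea is as follows. Right singular vectors with small singular value live
where the curvature has $q$ negative eigenvalues, and left ones live where it
has $q+1$. Along a path without defect, almost all small singular values are
therefore multiplied by about $\e^{ks}$. The rates exceeding $s$ are those
which are still positive at time $s$, and these are counted by a Morse
integral.

The variation formula behind this argument is that of Ray and Singer
\cite{RS}, used here in a single degree and for exponentially long times. The
description of solutions of $\theta_w^n=0$ by holomorphic curves attached to
the graph of $\partial\phi$ is due to Semmes and Donaldson \cite{Se,Do}, and
infinite strips appear in \cite{CFH}. We construct our strips by the center
manifold method for elliptic equations \cite{Ki}.

\subsection{Possible generalizations}
Theorem \ref{thm:transport} gives a Weyl law for as long as \eqref{DO} has an
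admissible path of solutions. We prove that it has one only for $\tau<\tau_0$,
and we make no claim for large $\tau$, where the strips may cross. We obtain
neither a quantitative remainder nor the asymptotics of individual singular
values. Both seem within reach of a finer analysis along the strips.

\subsection{Notation}
The letter $C$ denotes positive constants which may change from line to line.
A subscript on $C$ or $\mO$ indicates an additional dependence. For
$u,v\in\C^n$ we write $u\cdot v=\sum u_jv_j$, and $J$ is the complex structure
of $X$.

\section{A priori estimates and transport}

\subsection{Heat kernels}
Let $w$ be smooth, and replace $\phi$ by $\phi+w$. Multiplication by
$\e^{-kw}$ identifies the new $L^2$ spaces with the old ones, and $\db$ with
$d=\e^{-kw}\circ\db\circ\e^{kw}$. Let $\Box_i$ be $d^*d+dd^*$ in degree $i$.
For $\alpha\ge1$, let $K_i(x)$ be the trace of the kernel of
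$\e^{-\alpha\Box_i/k}$ at $(x,x)$. By Bismut's theorem \cite{Bi},
\cite[Theorem 1.6.1]{MM}, uniformly on $X$,
\begin{equation}\label{heat}
\begin{split}
 \lim_{k\to\infty}k^{-n}K_i
 &=\sum_{|I|=i}\ \prod_{j\in I}\frac{\lambda_j}{\e^{2\pi\alpha\lambda_j}-1}
 \prod_{j\notin I}\frac{\lambda_j}{1-\e^{-2\pi\alpha\lambda_j}}\\
 &=m_i(\theta_w)+\mO(\alpha^{-1}),
\end{split}
\end{equation}
where $\lambda_j=\lambda_j(\theta_w)$. The second equality holds because the
two fractions differ from $\max(-\lambda_j,0)$ and $\max(\lambda_j,0)$ by at
most $1/(2\pi\alpha)$. We also have
\begin{equation}\label{dom}
 K_i\le C_\alpha k^n,\quad\text{uniformly when $\theta_w$ stays bounded.}
\end{equation}
Indeed $2\Box_i$ is a Bochner Laplacian plus a potential of size $\mO(k)$
\cite[Theorem 1.4.7]{MM}. Its heat kernel at time $\alpha/2k$ is therefore
dominated by $\e^{C\alpha}$ times the scalar heat kernel \cite{HSU}.

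Let $t_j(w)$ be the positive singular values of $d$ in degree $q$. By the Hodge
decomposition, for $T>0$,
\begin{equation}\label{alt}
 \sum_{i\le q}(-1)^{q-i}\tr\e^{-T\Box_i}
 =\chi_q(k)+\sum_j\e^{-Tt_j(w)^2}.
\end{equation}

\begin{prop}\label{prop:upper}
If $w$ is smooth and $-\tau\le w\le0$, then
$\limsup_k k^{-n}N_q(k,\tau)\le M_q(\theta_w)$.
\end{prop}

\begin{proof}
The $t_j$ are the min-max values of $\|\db u\|/\operatorname{dist}(u,\ker\db)$.
Changing the weight multiplies the numerator and the denominator by factors in
$[1,\e^{k\tau}]$, so $t_j(w)\le\e^{k\tau}t_j$. Hence
\[
 N_q(k,\tau)\le\chi_q(k)+\e^{\alpha/k}\sum_j\e^{-\alpha t_j(w)^2/k}.
\]
Apply \eqref{alt}, \eqref{dom} and \eqref{heat}, and let $\alpha\to\infty$.
\end{proof}

\subsection{The transport equation}
\begin{proof}[Proof of Theorem \ref{thm:transport}]
1. Assume first that the path is smooth. Fix $\alpha\ge1$. Let $Z(s,\nu)$ be
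the quantity \eqref{alt} for $w=w_s$ and
\[
 T=\frac\alpha k\,\e^{2k\nu},\qquad\nu\ge0 .
\]
Choose orthonormal singular vectors in degree $q$, so that $du_j=t_jv_j$ and
$d^*v_j=t_ju_j$, where in this step $t_j=t_j(w_s)$. Since
$\dot d=k[d,\dot w]$,
\begin{equation}\label{var}
 \Rea(\dot du_j|v_j)=kt_j\int_X\dot w\,(|u_j|^2-|v_j|^2)\,dV .
\end{equation}
Duhamel's formula gives
$\partial_s\tr\e^{-T\Box_i}=-T\tr(\dot\Box_i\e^{-T\Box_i})$, and
\[
 (\dot\Box_iu|u)=2\Rea(\dot du|du)+2\Rea(\dot d^*u|d^*u).
\]
We compute the trace in a basis made of harmonic forms, right singular vectors
from degree $i$ and left singular vectors from degree $i-1$. Harmonic forms
contribute nothing. The two members of a singular pair give equal
contributions in consecutive degrees. The alternating sum therefore
telescopes, and
\[
 \partial_sZ=-2T\sum_jt_j\e^{-Tt_j^2}\Rea(\dot du_j|v_j).
\]
Also $\partial_\nu Z=-2kT\sum_jt_j^2\e^{-Tt_j^2}$. With \eqref{var} we get
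\[
 (\partial_s-\partial_\nu)Z=-\sum_j2kTt_j^2\e^{-Tt_j^2}
 \int_X\big(\dot w|u_j|^2-(\dot w+1)|v_j|^2\big)dV .
\]
Now $\int_0^\infty2kTt^2\e^{-Tt^2}d\nu=\e^{-\alpha t^2/k}$, and
\[
 \sum_j\e^{-\alpha t_j^2/k}|u_j|^2\le K_q,\qquad
 \sum_j\e^{-\alpha t_j^2/k}|v_j|^2\le K_{q+1}.
\]
Integrating along the lines $s+\nu=\mathrm{const}$, we obtain
\begin{equation}\label{L1}
 \int_0^\tau|Z(0,s)-Z(s,0)|\,ds
 \le\int_0^\tau\!\!\int_X\big(|\dot w|K_q+|\dot w+1|K_{q+1}\big)dV\,ds ,
\end{equation}
where $K_q$, $K_{q+1}$ are taken for the weight $\phi+w_s$.

2. We identify the two terms on the left. For $t>0$ and $k\ge2$, the
substitution $r=t\e^{k\nu}$ gives
\begin{align*}
 \int_0^\infty\big|\e^{-Tt^2}-\mathbf 1_{t\le\e^{-k\nu}}\big|\,d\nu
 &=\frac1k\int_t^\infty\big|\e^{-\alpha r^2/k}-\mathbf 1_{r\le1}\big|\frac{dr}r\\
 &\le C_\alpha\frac{\log k}k\,\e^{-\alpha t^2/2k}.
\end{align*}
Sum over the singular values of $P_k$ and use \eqref{dom} at time $\alpha/2$.
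This yields
\[
 \int_0^\tau|Z(0,s)-N_q(k,s)|\,ds=\mO_\alpha(k^{n-1}\log k).
\]
By \eqref{heat}, $k^{-n}Z(s,0)$ tends to $M_q(\theta_{w_s})+\mO(\alpha^{-1})$.
Divide \eqref{L1} by $k^n$ and let $k\to\infty$, using \eqref{dom} for
dominated convergence. Letting $\alpha\to\infty$ gives \eqref{transport}.

3. For a general admissible path, set $w_s=0$ for $s<0$. Regularize by a
partition of unity and convolution in $(s,x)$, with a kernel supported in
$s>0$. The regularized paths are smooth and vanish at $s=0$. Their derivatives
$\dot w$ and $\partial\db w$ stay bounded and converge in $L^1$. Since the
$m_i$ are continuous, both sides of \eqref{transport} pass to the limit.

4. Suppose that the $w_s$ solve \eqref{DO}. The following statements hold
almost everywhere. On $\{-s<w<0\}$ all $m_i(\theta_w)$ vanish. On $\{w=0\}$ we
have $\dot w=0$, $\theta_w=\theta$, and $m_i(\theta_w)=0$ for $i>q$. On
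$\{w=-s\}$ we have $\dot w=-1$, and $m_i(\theta_w)=0$ for $i\le q$. This gives
the last assertion.
\end{proof}

\section{Holomorphic strips}
In this section we assume \eqref{F} and prove Theorem \ref{thm:action}. A strip
will follow a curve in $\Gamma$. This curve is in general not closed and is
not known in advance, so we treat its velocity as one of the unknowns.

\subsection{A dilation argument}
The set $\Gamma$ is a compact smooth hypersurface. Put
$H=T\Gamma\cap JT\Gamma$. By \eqref{F}, $TX|_\Gamma=K\oplus H$, and $\theta$ is
nondegenerate on $H$, with $q$ negative eigenvalues. Let $H=H_-\oplus H_+$ be
its splitting into negative and positive spectral subspaces. The real line
$K\cap T\Gamma$ contains exactly one vector $R$ with
\[
 \pi|R|^2\,d\lambda(JR)=1 .
\]
An \emph{adapted frame} at $m\in\Gamma$ is a complex linear isomorphism
$e:\C^n\to T_mX$ whose first vector is $R$ and whose other vectors form bases
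of $H_-$ and $H_+$ in which $\phi_{j\overline l}=\sigma_j\delta_{jl}$, with
$\sigma_j=\mp1$ on $H_\mp$. These frames form a compact principal bundle
$\mathcal F\to\Gamma$ with group $U(q)\times U(n-1-q)$. We fix a connection on
it. For $V\in\R\times\C^{n-1}$ we have $eV\in T_m\Gamma$, and we denote its
horizontal lift by $\mathcal B(e)V$.

There are holomorphic maps $E_m$ from a neighborhood of $0\in T_mX$ to $X$,
depending smoothly on $m$, with $E_m(0)=m$ and $dE_m(0)=\mathrm{id}$. To
construct them, take finitely many charts $\kappa_\nu$ and a subordinate
partition of unity $\chi_\nu$, and invert
\[
 p\longmapsto\sum_\nu\chi_\nu(m)(d_m\kappa_\nu)^{-1}
 \big(\kappa_\nu(p)-\kappa_\nu(m)\big).
\]
If $Y$ is a vector field with $Y(m)\in K$, then $\theta(Y,JY)$ agrees with
$\lambda|Y(m)|^2$ up to terms of second order at $m$. Hence, in the chart
$z\mapsto E_m(ez)$, for $j,l\ge2$,
\[
 \phi_{1\overline1}=\tfrac12\Ima z_1+\mO(|z|^2),\quad
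 \phi_{1\overline j}=\mO(|z|),\quad
 \phi_{j\overline l}=\sigma_j\delta_{jl}+\mO(|z|).
\]
For small $\varrho>0$ we use the dilated charts
\[
 E_{e,\varrho}(z)=E_m(e\Delta_\varrho z),\qquad
 \Delta_\varrho(z_1,z')=(\varrho^2z_1,\varrho^3z'),\qquad|z|\le3 .
\]
The matrix $\Theta$ with entries
$\varrho^{-6}(\phi\circ E_{e,\varrho})_{j\overline l}$ then satisfies
\begin{equation}\label{Theta}
 \Theta(e,\varrho,z)=\operatorname{diag}(\tfrac12\Ima z_1,\sigma_2,\dots,\sigma_n)
 +\varrho\,\Theta^1(e,\varrho,z),
\end{equation}
with $\Theta^1$ smooth up to $\varrho=0$.

Given $e_0\in\mathcal F$ and a bounded continuous $V:\R\to\R\times\C^{n-1}$,
define $e(x)\in\mathcal F$ by
\begin{equation}\label{frame}
 e'(x)=\mathcal B(e(x))\Delta_\varrho V(x),\qquad e(0)=e_0 .
\end{equation}
For fixed $z$, write the velocity of $x\mapsto E_{e(x),\varrho}(z)$ in the
chart $E_{e(x),\varrho}$ as $A(e,\varrho,z)V$. It is holomorphic in $z$. In the
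undilated chart it equals
$\Delta_\varrho V+\mO(|\Delta_\varrho z||\Delta_\varrho V|)$, and the last term
is $\mO(\varrho^4)$. Therefore
\begin{equation}\label{A}
 A(e,\varrho,z)V=V+\varrho A^1(e,\varrho,z)V,
\end{equation}
with $A^1$ smooth up to $\varrho=0$.

We look for a strip $f(x+iy)=E_{e(x),\varrho}(g(x,y))$, with covector
$\varrho^6\sum\eta_jdz_j$ in the same moving chart. Put
$D=\partial_y-i\partial_x=-2i\partial_{\overline\zeta}$ and consider the system
\begin{align}
 Dg&=iA(e,\varrho,g)V,\label{s1}\\
 D\eta+i\big(\partial_z(AV)\big)^{t}\eta
 +2\Theta(e,\varrho,g)\,\partial_y\overline g&=c(x)\,\mathbf e_1,\label{s2}\\
 2\Rea\int_{-1}^1\eta\cdot\partial_yg\,dy&=\tfrac43,\label{s3}
\end{align}
where $\mathbf e_1=(1,0,\dots,0)$ and $c$ is an auxiliary real unknown. We
impose the side conditions
\begin{equation}\label{side}
 \eta|_{\partial\St}=0,\qquad\int_{-1}^1\Rea g_1\,dy=0,\qquad
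 \int_{-1}^1(2g_j+\sigma_j\overline\eta_j)\,dy=0\quad(j\ge2).
\end{equation}
Equation \eqref{s1} says that $f$ is holomorphic, and then
$f'=-i\partial_yg$. The first two terms of \eqref{s2} are the operator $D$
applied to the covector in a fixed chart, expressed in the moving one. So
\eqref{s2} with $c=0$ says that $\xi$ in \eqref{strip} is holomorphic, and
\eqref{s3} says that the action is $\frac43\varrho^6$. The two integral
conditions in \eqref{side} fix the position of the moving chart.

For $\varrho=0$ the system has the solution
\[
 g^0=iy\,\mathbf e_1,\qquad\eta^0=-\tfrac i2(1-y^2)\,\mathbf e_1,
 \qquad V^0=\mathbf e_1,\qquad c=0 .
\]

\subsection{The linearized problem}
For $\beta\in\{0,1\}$ and $j\in\{0,1\}$, let $\mathcal C^j_\beta$ be the space
of functions on $\St$, or on $\R$, with finite norm
\[
 \sup_{x_0\in\R}\e^{-\beta|x_0|}\|F\|_{C^{j,1/2}(\{|x-x_0|\le1\})}.
\]

\begin{lem}\label{lem:scalar}
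Let $F\in\mathcal C^0_\beta(\St)$, and let $b_\pm\in\mathcal C^1_\beta(\R)$ be
real. There is a unique pair $\Phi\in\mathcal C^1_\beta(\St)$,
$\gamma\in\mathcal C^0_\beta(\R)$, with $\gamma$ real, such that
\[
 D\Phi-i\gamma=F,\qquad\Ima\Phi(x,\pm1)=b_\pm(x),\qquad
 \int_{-1}^1\Rea\Phi\,dy=0 .
\]
It depends continuously on the data.
\end{lem}

\begin{proof}
Write $\Phi=\Phi_1+i\Phi_2$ and $F=F_1+iF_2$. The equation reads
\[
 \partial_y\Phi_1+\partial_x\Phi_2=F_1,\qquad
 \partial_y\Phi_2-\partial_x\Phi_1=F_2+\gamma .
\]
It implies $\Delta\Phi_2=\partial_xF_1+\partial_yF_2$, with boundary values
$b_\pm$. This Dirichlet problem has a unique solution in $\mathcal C^1_\beta$.
Indeed, the Green function of $\St$ and its gradient decay like
$\e^{-\pi|x-x'|/2}$ and $\beta<\pi/2$. Regularity follows from the Schauder
estimates in divergence form \cite[Section 8.11]{GT}, and uniqueness from the
Phragm\'en--Lindel\"of principle.

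The first equation and the integral condition now determine $\Phi_1$. The
distribution $\partial_y\Phi_2-\partial_x\Phi_1-F_2$ is independent of $y$.
Averaging in $y$ shows that it equals
$\gamma:=\frac12(b_+-b_--\int F_2\,dy)$. The second equation therefore holds,
and it gives $\partial_x\Phi_1\in\mathcal C^0_\beta$.
\end{proof}

Write $g=g^0+u$, $\eta=\eta^0+v$, $V=V^0+Y$ and $U=(u,v,Y,c)$. Let
$\mathcal X_\beta$ be the space of such $U$ with $u,v\in\mathcal C^1_\beta(\St)$
and $Y,c\in\mathcal C^0_\beta(\R)$, where $Y_1$ and $c$ are real and $(u,v)$
satisfies \eqref{side}. We denote its norm by $\|\cdot\|_\beta$. The
linearization of \eqref{s1}--\eqref{s3} at $\varrho=0$, $U=0$ is the equation
$\mathcal LU=(F,G,I)$ given by
\begin{gather*}
 Du-iY=F,\\
 Dv_1+y\,\partial_y\overline u_1-i\Ima u_1-c=G_1,\qquad
 Dv_j+2\sigma_j\partial_y\overline u_j=G_j\quad(j\ge2),\\
 2\Rea\int_{-1}^1(iv_1-iyu_1)\,dy=I .
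\end{gather*}
In the last line we have integrated by parts. Let $\mathcal Y_\beta$ be the
space of $(F,G,I)$ with $F,G\in\mathcal C^0_\beta(\St)$ and real
$I\in\mathcal C^1_\beta(\R)$.

\begin{lem}\label{lem:linear}
The operator $\mathcal L:\mathcal X_\beta\to\mathcal Y_\beta$ is an
isomorphism.
\end{lem}

\begin{proof}
The components decouple. For the first one, define $\Phi$ by
$v_1=-\frac i2\Phi+iy\Ima u_1$. We have
\[
 D(iy\Ima u_1)+y\,\partial_y\overline u_1-i\Ima u_1=y\Rea Du_1=y\Rea F_1 .
\]
The equations with right hand sides $G_1$ and $I$ thus become
\[
 D\Phi-2ic=2i(G_1-y\Rea F_1),\qquad\int_{-1}^1\Rea\Phi\,dy=I .
\]
The condition $v_1=0$ at $y=\pm1$ becomes $\Ima\Phi=0$ and
$\Ima u_1=\pm\frac12\Rea\Phi$. Lemma \ref{lem:scalar}, applied to $\Phi-I/2$
with $\gamma=2c+I'/2$, determines $\Phi$ and $c$. A second application
determines $u_1$ and $Y_1$.

For $j\ge2$ put $\widetilde u=\overline u_j+\sigma_jv_j$. Since
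$D\overline u_j=2\partial_y\overline u_j-\overline{Du_j}$, the equations are
equivalent to
\[
 Du_j-iY_j=F_j,\qquad
 D\widetilde u-i\overline Y_j=\sigma_jG_j-\overline F_j .
\]
Consider $u_j+\widetilde u$ and $-i(u_j-\widetilde u)$. By \eqref{side}, both
are real on $\partial\St$ and have real parts of mean zero in $y$, and these
conditions are equivalent to \eqref{side}. They solve the equation of Lemma
\ref{lem:scalar} with $\gamma=2\Rea Y_j$ and $\gamma=2\Ima Y_j$ respectively.
\end{proof}

\subsection{Construction of the strips}
We embed $\mathcal F$ in a Euclidean space and extend the coefficients
smoothly.

\begin{prop}\label{prop:strips}
There is a constant $C_0$ such that, for small $\varrho>0$ and every
$e_0\in\mathcal F$, the system \eqref{frame}, \eqref{s1}--\eqref{side} has a
unique solution with $\|U\|_0\le C_0\varrho$. It has $c=0$, and so defines a
tunneling strip of action $\frac43\varrho^6$. The solutions for
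$(e_0,\varrho)$ and $(\widetilde e_0,\widetilde\varrho)$, with
$\widetilde\varrho\le\varrho$, satisfy
\begin{equation}\label{lip}
\begin{split}
 \|U-\widetilde U\|_1
 &\le C\big(\varrho|e_0-\widetilde e_0|+\varrho-\widetilde\varrho\big),\\
 \|e-\widetilde e\|_{\mathcal C^0_1}
 &\le C\big(|e_0-\widetilde e_0|+\varrho-\widetilde\varrho\big).
\end{split}
\end{equation}
\end{prop}

\begin{proof}
1. By \eqref{Theta} and \eqref{A}, the system has the form
\[
 \mathcal LU=Q(U)+\varrho\,\mathcal R(e,\varrho,U),
\]
where
\[
 Q(U)=\Big(0,\ -\Ima u_1\,\partial_y\overline u_1\,\mathbf e_1,\
 -2\Rea\int_{-1}^1v\cdot\partial_yu\,dy\Big).
\]
The first two components of $\mathcal R$ are smooth functions of
$e(x),\varrho,y,u,v,\partial_yu,Y$, and the third is zero. Since $v=0$ on
$\partial\St$,
\[
 \partial_x\int v\cdot\partial_yu\,dy
 =\int(\partial_xv\cdot\partial_yu-\partial_yv\cdot\partial_xu)\,dy .
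\]
So the bilinear map associated with $Q$ is bounded from
$\mathcal X_0\times\mathcal X_\beta$ to $\mathcal Y_\beta$.

Let $\mathcal T(U)=\mathcal L^{-1}(Q(U)+\varrho\mathcal R)$, where $e$ is
determined from $U$ by \eqref{frame}. For $\|U\|_0\le1$ we have
$\|\mathcal T(U)\|_0\le C(\|U\|_0^2+\varrho)$. Hence $\mathcal T$ preserves the
ball $\|U\|_0\le C_0\varrho$ if $C_0$ is large and $\varrho$ is small.

2. Take $U,\widetilde U$ in this ball, with data $(e_0,\varrho)$ and
$(\widetilde e_0,\widetilde\varrho)$. By \eqref{frame},
\[
 |e'-\widetilde e\,'|\le C\varrho^2|e-\widetilde e|
 +C|Y-\widetilde Y|+C(\varrho-\widetilde\varrho).
\]
When $C\varrho^2\le1/2$, Gronwall's lemma gives
\[
 \|e-\widetilde e\|_{\mathcal C^0_1}\le
 C\big(|e_0-\widetilde e_0|+\|U-\widetilde U\|_1+\varrho-\widetilde\varrho\big).
\]
Composition with a smooth function is Lipschitz on bounded subsets of
$C^{0,1/2}$. Using this on each rectangle $\{|x-x_0|\le1\}$, we find
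\[
 \|\mathcal T(U)-\widetilde{\mathcal T}(\widetilde U)\|_1\le
 C\big(\varrho\|U-\widetilde U\|_1+\varrho|e_0-\widetilde e_0|
 +\varrho-\widetilde\varrho\big).
\]
The ball is complete for $\|\cdot\|_1$. The contraction principle gives
existence, uniqueness and \eqref{lip}.

3. It remains to show that $c=0$. The map $f$ is $C^1$, and holomorphic by
\eqref{s1}. Let $\omega$ be twice the real part of the pairing of the covector
with $f'\,d\zeta$. Since $\sum\Theta_{j\overline l}f_j'\overline{f_l'}$ is
real, \eqref{s2} gives
\[
 d\omega=-2\varrho^6c(x)\,\Rea f_1'\ dx\wedge dy,\qquad
 f_1'=-i\partial_yg_1=1+\mO(\varrho).
\]
The form $\omega$ vanishes on $\partial\St$. By \eqref{s3} it has the same
integral on all vertical segments. Stokes' formula on the rectangles
$[x_1,x_2]\times[-1,1]$ now gives $c=0$.
\end{proof}

The system is equivariant under the structure group of $\mathcal F$. By
uniqueness, the strip depends only on $\varrho$ and on the base point $m$ of
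$e_0$. We denote it by $(f_m,\eta_m)$, where $\eta_m$ now stands for the
covector itself. Let $W_m$ be the primitive of $\omega$ which vanishes on the
upper edge. The system is also invariant under translation in $x$. So, if
$m(x)$ is the base point of $e(x)$,
\begin{equation}\label{transl}
 (f_m,\eta_m,W_m)(x+iy)=(f_{m(x)},\eta_{m(x)},W_{m(x)})(iy).
\end{equation}
Since $v$ vanishes on $\partial\St$ and is $\mO(\varrho)$ in $C^1$, we have
\begin{equation}\label{mono}
 \partial_yW_m=\varrho^6(1-y^2)(1+\mO(\varrho)).
\end{equation}
Thus $W_m$ increases from $-\frac43\varrho^6$ to $0$ across the strip.

\subsection{The action and the obstacle problem}
Put $\Psi_\varrho(m,y)=f_m(iy)$ for $(m,y)\in\Gamma\times[-1,1]$. Near $\Gamma$
we use the coordinates $(m,t)\mapsto E_m(tJR)$, in which $\lambda$ has the sign
of $t$. By Proposition \ref{prop:strips},
\begin{equation}\label{Psi}
 \Psi_\varrho(m,y)=E_m\big(\varrho^2yJR+r_\varrho(m,y)\big),
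\end{equation}
where $r_\varrho=\mO(\varrho^3)$ has Lipschitz constant $\mO(\varrho^3)$ in
$(m,y)$ and $\mO(\varrho^2)$ in $\varrho$.

Set $t=\varrho^2y$, and extend $r_\varrho$ to $\pm t\ge\varrho^2$ as
$r_\varrho(m,\pm1)$ times a fixed cutoff function of $t$. Then \eqref{Psi}
becomes a map $X\to X$ which differs from the identity by $\mO(\varrho)$ in
Lipschitz norm. For small $\varrho$ it is a bi-Lipschitz homeomorphism. It
follows that $\Psi_\varrho$ is bi-Lipschitz onto a closed layer
\[
 \Omega_\varrho=\{t_-(m,\varrho)\le t\le t_+(m,\varrho)\}.
\]
The functions $t_\pm$ are Lipschitz in $m$, and $t_\pm\mp\varrho^2$ is
$\mO(\varrho^3)$, with Lipschitz constant $\mO(\varrho^2)$ in $\varrho$. Hence
$\pm t_\pm$ is continuous and strictly increasing in $\varrho$, with limit $0$
as $\varrho\to0$. We can therefore define
\[
 S=\tfrac43\varrho^6\ \text{ on }\partial\Omega_\varrho,\qquad
 S=0\ \text{ on }\Gamma .
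\]
Together with \eqref{transl}, this proves the first part of Theorem
\ref{thm:action}.

For $\tau=\frac43\varrho^6$, define a function $w_\tau$ and a $(1,0)$-form
$\eta$ on $X$ as follows. On $\Omega_\varrho$ put
\[
 w_\tau(\Psi_\varrho(m,y))=W_m(iy),\qquad
 \eta(\Psi_\varrho(m,y))=\eta_m(iy).
\]
Outside $\Omega_\varrho$ put $\eta=0$, and put $w_\tau=0$ where $\lambda>0$ and
$w_\tau=-\tau$ where $\lambda<0$. Both are Lipschitz. In the undilated chart,
$\eta$ has components $\varrho^4(\eta^0_1+v_1)$ and $\varrho^3v_j$, $j\ge2$. By
Proposition \ref{prop:strips}, these are $\mO(\varrho^4)$, with Lipschitz
constant $\mO(\varrho^4)$ in $(m,y)$. So, on $X$,
\begin{equation}\label{eta}
 |\eta|=\mO(\varrho^4),\qquad\operatorname{Lip}(\eta)=\mO(\varrho^2).
\end{equation}

\begin{prop}\label{prop:w}
For small $\tau$, the function $w_\tau$ is the unique $C^{1,1}$ solution of
\eqref{DO}, and $\{-\tau<w_\tau<0\}=\{S<\tau\}$. With $w_0=0$, the functions
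$w_s$, $0\le s\le\tau$, form an admissible path.
\end{prop}

\begin{proof}
Write $w=w_\tau$. The description of $\{-\tau<w<0\}$ follows from \eqref{mono}.

1. We show that $\partial w=\eta$. Let $(m,y)$ be a point at which
$\Psi_\varrho$ and $w\circ\Psi_\varrho$ are differentiable, and move $m$ along
a smooth curve. By \eqref{lip}, the difference quotients of $f_m$ and $W_m$ are
$\mO(\e^{|x|})$, and they are locally bounded in $C^{0,1/2}(\St)$. Along a
subsequence they converge locally uniformly to limits $\dot f$ and $\dot W$.
Here $\dot f$ is a holomorphic section of $f_m^*TX$.

In a local chart, $\partial_\zeta(W_m+\phi\circ f_m)=\xi\cdot f_m'$ is
holomorphic, so $W_m+\phi\circ f_m$ is harmonic. Its variation
$\dot W+2\Rea(\partial\phi\cdot\dot f)$ is then harmonic too. So is
$2\Rea(\xi\cdot\dot f)$. Their difference
\[
 \dot W-2\Rea(\eta_m\cdot\dot f)
\]
is a globally defined harmonic function on $\St$. It vanishes on $\partial\St$
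and is $\mO(\e^{|x|})$. Since $1<\pi/2$, it is zero.

Evaluating at $\zeta=iy$, we see that
$d(w\circ\Psi_\varrho)=\Psi_\varrho^*(2\Rea\eta)$ in the directions of
$\Gamma$. In the direction of $y$ this holds by the definition of $W_m$. Thus
$dw=2\Rea\eta$ almost everywhere. By \eqref{eta}, $w\in C^{1,1}(X)$ with norm
$\mO(\varrho^2)$.

2. By \eqref{transl} and Step 1, $\partial(\phi+w)\circ f_m$ is holomorphic. At
every interior point of $\Omega_\varrho$ where $\partial w$ is differentiable,
the nonzero vector $f_m'$ therefore lies in $\ker\theta_w$. Since
$\theta_w=\theta+\mO(\varrho^2)$, the only eigenvalue which can vanish there is
$\lambda_{q+1}(\theta_w)$. Outside $\Omega_\varrho$ we have $\theta_w=\theta$.
So $w$ solves \eqref{DO}.

3. Let $\widetilde\varrho\le\varrho$ and
$\widetilde\tau=\frac43\widetilde\varrho^{\,6}$. By \eqref{lip}, replacing
$\varrho$ by $\widetilde\varrho$ changes $W_m(iy)$ by
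$\mO(\varrho^5)(\varrho-\widetilde\varrho)$, and it moves $\Psi_\varrho(m,y)$
by $\mO(\varrho)(\varrho-\widetilde\varrho)$. As
$dw_{\widetilde\tau}=\mO(\varrho^4)$, we get
\[
 |w_\tau-w_{\widetilde\tau}|\le C\varrho^5(\varrho-\widetilde\varrho)
 \le C(\tau-\widetilde\tau)\quad\text{on }\Omega_\varrho .
\]
Outside $\Omega_\varrho$ the difference is $0$ or $\widetilde\tau-\tau$. The
path is therefore admissible.

4. For uniqueness, let $\chi\in C^\infty(X)$ be equal to $\lambda^2$ near
$\Gamma$. By \eqref{F}, the form $i\partial\db\chi$ is positive on $K$. For
small $\tau$, it is then uniformly positive on $\ker\theta_w$ almost everywhere
in $\Omega_\varrho$. Moreover $|\lambda|$ is bounded below outside
$\Omega_\varrho$. By first order perturbation theory, there is $c>0$ such that,
for small $\epsilon>0$ and almost everywhere,
\[
 \lambda_{q+1}(\theta_{w-\epsilon\chi})\le-c\epsilon\ \text{ on }\{w<0\},\qquad
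 \lambda_{q+1}(\theta_{w+\epsilon\chi})\ge c\epsilon\ \text{ on }\{w>-\tau\}.
\]
Suppose that $\widetilde w$ is another $C^{1,1}$ solution, with
$\max(\widetilde w-w)>0$. For small $\epsilon$, the function
$\widetilde w-w+\epsilon\chi$ attains its maximum at a point where
$\widetilde w>w$. Near this point $\widetilde w>-\tau$ and $w<0$. Jensen's
lemma \cite[Lemma A.3]{CIL} gives a sequence converging to this point, outside
any prescribed null set, along which the Hessian of the function is $\le o(1)$.
Along such a sequence,
\[
 0\le\lambda_{q+1}(\theta_{\widetilde w})
 \le\lambda_{q+1}(\theta_{w-\epsilon\chi})+o(1)\le-c\epsilon+o(1),
\]
which is impossible. The same argument with $w+\epsilon\chi$ excludes
$\max(w-\widetilde w)>0$.
\end{proof}

This completes the proof of Theorem \ref{thm:action}.

\section{Counting singular values}

\subsection{The case of a fold}
\begin{proof}[Proof of Theorem \ref{thm:weyl}]
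By Proposition \ref{prop:w} and Theorem \ref{thm:transport}, the functions
$k^{-n}N_q(k,\cdot)$ converge in $L^1_{\rm loc}(]0,\tau_0[)$ to
\[
 M_q(\theta_{w_s})=\frac{(-1)^q}{n!}\int_{\{w_s=0\}}\theta^n
 =M_q(\theta)-\frac1{n!}\int_{X(q)\cap\{S<s\}}|\theta^n| .
\]
The limit is continuous in $s$, because the level sets of $S$ have measure
zero. Each $N_q(k,\cdot)$ is monotone, so the convergence is locally uniform.
This gives the first equality in \eqref{weyl2}. Taking differences gives
\eqref{weyl}.

By Proposition \ref{prop:upper}, the infimum in \eqref{weyl2} is at least the
limit. Conversely, regularizing $w_\tau$ by convolution and a partition of
unity gives smooth functions with values in $[-\tau,0]$, for which $M_q$ tends
to $M_q(\theta_{w_\tau})$.
\end{proof}

\subsection{The generic case}
Here we use an explicit path with a small defect, built on the cubic profile of
the model strip.

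\begin{proof}[Proof of Theorem \ref{thm:generic}]
Fix a small $\epsilon>0$. Constants without a subscript do not depend on it.
The function $\lambda$ is Lipschitz on $X$ and smooth near $\Gamma'$. On
$\Gamma'$ put
\[
 d\mu=\frac{d\sigma}{|d\lambda|},\qquad
 \Lambda=\prod_{j\ne q+1}|\lambda_j|,\qquad
 b_0^3=\frac3{4\pi}\big\|d\lambda|_K\big\|^2 ,
\]
so that $\kappa=\frac12\int\Lambda b_0^2\,d\mu$. The functions $\Lambda$ and
$b_0$ are bounded. We extend them to a neighborhood of $\Gamma'$, using the
eigenline of $\lambda$ in place of $K$.

1. The compact set $\Gamma''=\Gamma\setminus\Gamma'$ has an open neighborhood
$\mathcal U$ such that
\begin{equation}\label{vol}
 \operatorname{vol}(\mathcal U\cap\{|\lambda|\le\delta\})\le\epsilon\delta
 \quad\text{for all }\delta>0 .
\end{equation}
Indeed, at a point of $\Gamma''$, condition \eqref{G} provides a direction $v$
with $(\nabla_v\theta)|_K=\mathrm{id}$. In a small coordinate box, $\lambda$
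increases at rate at least $1/2$ along the lines parallel to $v$. Each such
line meets $\{|\lambda|\le\delta\}$ in a set of length at most $4\delta$. By
\eqref{G} again, $\Gamma''$ lies in a countable union of submanifolds of
codimension at least $4$. Its projection along $v$ therefore has measure zero,
and \eqref{vol} follows by compactness. The coarea formula then gives
$\mu(\mathcal U\cap\Gamma')\le\epsilon$. In particular $\mu$ is finite, and so
is $\kappa$.

2. Choose $\chi\in C_c^\infty(\mathcal U;[0,1])$ equal to $1$ near $\Gamma''$,
and put $B=1+\sup_{\Gamma'}b_0$. Choose $b\in C^\infty(X)$ with $0<b\le B$ and
\[
 b=B\ \text{ near }\operatorname{supp}\chi,\qquad
 b\ge b_0\ \text{ on }\Gamma',\qquad
 b\le b_0+\epsilon\ \text{ on }\Gamma\setminus\mathcal U .
\]
Let $\ell_\delta$ be a regularization of $\lambda$ at scale $\delta$, made with
an even kernel. Then
\[
 |\ell_\delta-\lambda|\le C\delta,\qquad
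 |\nabla\ell_\delta|+|\partial_\delta\ell_\delta|\le C,\qquad
 |\nabla^2\ell_\delta|\le C/\delta .
\]
On compact sets where $\lambda$ is smooth, $\ell_\delta-\lambda=\mO(\delta^2)$
in $C^2$ and $\partial_\delta\ell_\delta=\mO(\delta)$. Let $W\in C^{1,1}(\R)$ be
equal to $\frac34(t-t^3/3)-\frac12$ on $[-1,1]$, to $0$ for $t\ge1$, and to
$-1$ for $t\le-1$. We use the admissible path
\[
 w_s=sW(t),\qquad t=\frac{\ell_\delta}{b\,\delta},\qquad\delta=s^{1/3}.
\]
For $s$ small, depending on $\epsilon$, we have $|\dot w|\le C$. We split the
integrals defining $\mathcal E(s)$ and $M_q(\theta)-M_q(\theta_{w_s})$ by means
of $\chi$ and $1-\chi$.

3. On $\operatorname{supp}\chi$ we have $\partial\db w_s=\mO(\delta)$. Where
$\lambda>C\delta$ we have $w_s=0$, and where $\lambda<-C\delta$ we have
$w_s=-s$, so both integrands vanish there. On $\{|\lambda|\le C\delta\}$ all
the $m_i(\theta)$ and $m_i(\theta_{w_s})$ are $\mO(\delta)$. By \eqref{vol},
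this part contributes $\mO(\epsilon\delta^2)$ to both integrals.

4. On $\operatorname{supp}(1-\chi)$, for small $\delta$, both integrands vanish
outside the layer $\{|t|<1\}$. In this layer
$t=\lambda/(b\delta)+\mO_\epsilon(\delta)$ and $W''(t)=-\frac32t$, so
\[
 \theta_{w_s}=\theta-\frac{3\lambda}{2b^3}\,
 \frac i\pi\partial\lambda\wedge\db\lambda+\mO_\epsilon(\delta^2).
\]
The form $\frac i\pi\partial\lambda\wedge\db\lambda$ has the eigenvalue
$\|d\lambda|_K\|^2/2\pi$ when restricted to $K$. Hence
\[
 \lambda_{q+1}(\theta_{w_s})=\lambda\,(1-b_0^3/b^3)+\mO_\epsilon(\delta^2).
\]
The other eigenvalues change by $\mO_\epsilon(\delta)$ and keep their signs. We
integrate by the coarea formula and add the contribution of Step 3:
\begin{align*}
 \mathcal E(s)&\le C\delta^2\int_{\Gamma'}\Big(b^2-\frac{b_0^3}b\Big)d\mu
 +C\epsilon\delta^2+\mO_\epsilon(\delta^3),\\
 M_q(\theta)-M_q(\theta_{w_s})
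 &=\frac{\delta^2}2\int_{\Gamma'}(1-\chi)\Lambda\frac{b_0^3}b\,d\mu
 +\mO(\epsilon\delta^2)+\mO_\epsilon(\delta^3).
\end{align*}
On $\Gamma'$ we have $0\le b^2-b_0^3/b\le3b(b-b_0)$ and
$0\le b_0^2-b_0^3/b\le b_0(b-b_0)$. By the choice of $b$, and since
$\mu(\mathcal U\cap\Gamma')\le\epsilon$, we conclude that for small $s$
\[
 \mathcal E(s)+\big|M_q(\theta)-M_q(\theta_{w_s})-\kappa s^{2/3}\big|
 \le C\epsilon s^{2/3}.
\]

5. Put $G_k(s)=M_q(\theta)-k^{-n}N_q(k,s)$. For small $\tau$, Theorem
\ref{thm:transport} gives
\[
 \limsup_{k\to\infty}\int_0^{2\tau}|G_k(s)-\kappa s^{2/3}|\,ds
 \le C\epsilon\tau^{5/3}.
\]
The function $G_k$ is nondecreasing. So $G_k(\tau)$ lies between its averages
over $[(1-\sqrt\epsilon)\tau,\tau]$ and $[\tau,(1+\sqrt\epsilon)\tau]$. It
follows that
\[
 \limsup_{k\to\infty}|G_k(\tau)-\kappa\tau^{2/3}|
 \le C\sqrt\epsilon\,\tau^{2/3}
\]
for all small $\tau$. Since $\epsilon$ is arbitrary, the theorem follows.
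\end{proof}

\end{document}
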